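\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Area}{\operatorname{Area}}

\title[Index one minimal surfaces in $3$-spheres]{Index one minimal surfaces of genus two and three in positively curved $3$-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct metrics of positive sectional curvature on the $3$-sphere, on the projective $3$-space and on infinitely many other closed $3$-manifolds with a two-sided closed immersed minimal surface of genus $3$, index $1$ and nullity $0$. We also show that every spherical space form, the $3$-sphere included, has a metric of positive sectional curvature whose two-sided closed embedded minimal surfaces of least area have genus $2$.
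\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed orientable $3$-manifold with positive Ricci curvature. Its min-max width is the area of an embedded minimal surface of index one, Zhou \cite{zhou} and Ketover, Marques and Neves \cite{kmn}. Ros \cite{ros1} proved that a two-sided closed minimal surface of index one in $M$, embedded or merely immersed, has genus at most $3$, and Schoen conjectured that the correct bound is $2$, see Neves \cite{neves} and Viana \cite{viana}. The simply connected case is of special interest: there the bound $2$ would give a proof by minimal surfaces of Hamilton's theorem \cite{hamilton} that $M$ is a sphere.

Viana \cite{viana} proved the conjecture for embedded surfaces in round space forms with large fundamental group. A counterexample in the projective space was proposed in \cite{ros2}, but the surface on which it is modelled has index at least $4$, see Remark \ref{rem} below. On the $3$-sphere with positive Ricci curvature, the only index one surfaces that we have found in the literature are spheres and tori. Tori occur in the Berger spheres with short fibres, where they even give the width, Torralbo and Urbano \cite{tu}, Viana \cite{viana}, Chen and Gaspar \cite{cg}.

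In this paper we show that the two remaining genera occur on the $3$-sphere.

\begin{theorem}\label{A}
There is a metric of positive sectional curvature on $S^3$ with a two-sided closed immersed minimal surface of genus $3$, index $1$ and nullity $0$. The immersion is injective on an open dense set.

The same is true for $RP^3$, for the lens spaces $L(p,2)$ with $p$ odd, and for all the tetrahedral and octahedral space forms. More generally, it is true for every closed $3$-manifold with finite fundamental group which is Seifert fibred over a sphere with cone points of orders $2,a,b$, where $1\leq a,b\leq 4$.
\end{theorem}

As the nullity is zero, these surfaces exist for an open set of metrics. So the bound of \cite{ros1} is sharp on the $3$-sphere, and Schoen's conjecture fails there for immersions. In \cite[Problem 1]{ros2} it is asked whether genus $3$ and index $1$ can occur, under positive Ricci curvature, in only finitely many manifolds. For immersions the answer is no. We stress that our surfaces have self-intersections, and that we do not settle the embedded version of either question.

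For embedded surfaces we prove that no bound smaller than Schoen's can hold on any manifold, even for the surface produced by min-max.

\begin{theorem}\label{B}
Every spherical space form, and in particular $S^3$, has a metric of positive sectional curvature for which all the two-sided closed embedded minimal surfaces of least area have genus $2$. Thus the width of this metric is attained by a surface of genus $2$ and index $1$, and every embedded minimal sphere or torus has larger area.
\end{theorem}

For round space forms with large non-abelian fundamental group, which have Heegaard genus $2$, this was shown in \cite{viana}. The main cases here are the sphere and the lens spaces, whose Heegaard genus is $0$ and $1$.

We outline the proofs. From \cite{ros2} we take the idea of twisting the Schwarz $P$ surface, which has index one by Ross \cite{ross}, and of keeping the positive curvature away from it. We divide $P$ by a vertical screw motion of angle $\pi/2$. This gives a surface of index one and nullity one in a flat manifold which fibres over the double of a right triangle, and the surface misses the fibres over the two acute vertices. Changing the manifold around these fibres we obtain $S^3$, but the resulting metric is not close to the flat one. The new step is to divide the length of the fibres by a large integer $m$ and to wrap the surface $m$ times along them. In this way the surface keeps its size, while the error caused by the change of topology becomes of order $1/m$.

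Theorem \ref{B} uses the same kind of metrics. When the fibres are short, an embedded minimal torus of small area lies over a simple geodesic of the base. All these geodesics are longer than the curves of a sweepout of the base parallel to the altitude of the triangle.

\begin{remark}\label{rem}
The twisted $P$ surface of \cite{ros2} is stated there to have index one. Claim 2 of that proof splits an eigenspace by means of a half-turn about a line of $P$. This half-turn does not normalize the group $I222$, so it need not act on the eigenspace. We show in Proposition \ref{four} that the index is at least $4$. Our proofs do not use the results of \cite{ros2}.
\end{remark}

\section{Preliminaries}

All $3$-manifolds are orientable, so a surface is two-sided if and only if it is orientable. Let $\Sigma$ be a two-sided closed connected minimal surface with unit normal $N$ and second fundamental form $A$. Its Jacobi operator is $L=\Delta+Ric(N)+|A|^2$ and its index form is
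\[
Q(u)=\int_\Sigma |\nabla u|^2-\big(Ric(N)+|A|^2\big)u^2 .
\]
We write $\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ for the eigenvalues of $-L$, repeated with multiplicity. The {\it index} and the {\it nullity} are the numbers of negative and of zero eigenvalues. A noncompact surface has index one if this is the supremum of the Dirichlet indices of its compact domains.

If $M$ is closed and has positive Ricci curvature, every closed embedded minimal surface is connected. If the surface is two-sided then it separates $M$, because $H_2(M,\Z)=0$. We denote by $W$ the Almgren--Pitts width of $M$. It is at most the supremum of the areas of the boundaries in any sweepout of $M$ by regions growing continuously from $\emptyset$ to $M$. We will use two known results.

\begin{theorem}[\cite{zhou}, \cite{mr}, \cite{kmn}]\label{width}
If $M$ is closed and has positive Ricci curvature, then $W$ is the least area of a two-sided closed embedded minimal surface in $M$. This least area is attained, and every surface attaining it has index one.
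\end{theorem}

\begin{theorem}[Ritor\'e \cite{ritore}; see also \cite{viana}]\label{rit}
A complete orientable minimal surface of index one, properly embedded in a complete noncompact orientable flat $3$-manifold, has total curvature greater than $-8\pi$. Equivalently, $\int|A|^2<16\pi$.
\end{theorem}

We also need a standard form of the implicit function theorem in the presence of a Killing field.

\begin{lemma}\label{ift}
Let $\Sigma$ be a two-sided closed embedded minimal surface in $(X,g_0)$ with index one and nullity one. Assume that $\xi$ is a Killing field and that $\psi=g_0(\xi,N)$ is not identically zero. Let $g$ be a metric, sufficiently $C^\infty$ close to $g_0$ near $\Sigma$, for which $\xi$ is also a Killing field. Then a small normal graph over $\Sigma$ is minimal for $g$ and has index one and nullity one.
\end{lemma}

\begin{proof}
Let $H_g(u)$ be the mean curvature of the graph $\Sigma_u$ of $u$. The kernel of $L$ is spanned by $\psi$. So, for $g=g_0$, the map
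\[
(C^{2,\alpha}(\Sigma)\cap\psi^\perp)\times\R\longrightarrow C^{0,\alpha}(\Sigma),\qquad (u,c)\mapsto H_g(u)-c\,\psi,
\]
has invertible derivative at the origin. Hence for $g$ near $g_0$ there are small $u$ and $c$ with $H_g(u)=c\,\psi$. The flow of $\xi$ preserves area, and therefore
\[
0=\int_{\Sigma_u}H_g(u)\,g(\xi,N)=c\int_{\Sigma_u}\psi\, g(\xi,N).
\]
The last integral is close to $\int_\Sigma\psi^2>0$, so $c=0$. By continuity $\lambda_0<0<\lambda_2$ on $\Sigma_u$. As $g(\xi,N)$ is a nonzero Jacobi function, $\lambda_1=0$.
\end{proof}

\section{Seifert manifolds over a right triangle}\label{seifert}

Let $S^1=\R/\Z$ act effectively and without fixed points on a closed $3$-manifold $M$, with generator $\xi$ and orbit map $\Pi:M\to B$. We say that $M$ is {\it of type $(2,a,b)$} if $\pi_1(M)$ is finite and the orbifold $B$ is a sphere with three marked points $v_0,v_1,v_2$ of orders $2,a,b$ and no other singular points. We allow $a$ or $b$ to be $1$; by a {\it cone point} we mean a point of order at least $2$. For Seifert manifolds see Scott \cite{scott}.

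The action $(e^{2\pi is}z,e^{4\pi is}w)$ makes $S^3\subset\mathbb{C}^2$ of type $(2,1,1)$. Dividing by the subgroup of odd order $p$ of this circle we get $L(p,2)$, again of type $(2,1,1)$. Dividing by the antipodal map we get $RP^3$, of type $(2,1,4)$. The prism, tetrahedral, octahedral and icosahedral space forms are of types $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$.

Finally, a lens space has an action of $\R^2/\Z^2$ whose two singular orbits are fixed by circles with non-parallel primitive directions $e_1,e_2\in\Z^2$. Choose a primitive $e$, not parallel to $e_2$, with $|\det(e,e_1)|=2$. The circle with direction $e$ makes the lens space of type $(2,1,|\det(e,e_2)|)$. So {\it every spherical space form is of type $(2,a,b)$ for some $a$ and $b$}.

\subsection{Metrics with short fibres}

Let $M$ be of type $(2,a,b)$ and let $h$ be a smooth orbifold metric on $B$ with Gauss curvature $K$. By Hodge theory on $B$, there is an invariant $1$-form $\eta$ on $M$ with $\eta(\xi)=1$ and $d\eta=2c\,\Pi^*dA_h$ for a constant $c$. We have $c\neq0$, since otherwise $\eta$ would be closed and not exact. For $\ell>0$ put
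\begin{equation}\label{metric}
g_\ell=\Pi^*h+\ell^2\eta^2 .
\end{equation}
The regular fibres have length $\ell$. As for the Berger spheres, O'Neill's formulas show that the curvature operator of $g_\ell$ has eigenvalues
\[
K-3c^2\ell^2,\qquad c^2\ell^2,\qquad c^2\ell^2 .
\]
Hence, {\it if $K>0$, the sectional curvature of $g_\ell$ is positive and uniformly bounded for all small $\ell$}.

\subsection{The metric of the base}\label{base}

Since $\pi_1(M)$ is finite, the orbifold Euler characteristic $1/a+1/b-1/2$ of $B$ is positive. So there are angles
\[
0<\alpha\leq\pi/a,\qquad 0<\beta\leq\pi/b,\qquad \alpha+\beta=\pi/2 .
\]
Let $O$ be the double of a Euclidean triangle with angles $\pi/2,\alpha,\beta$ at $v_0,v_1,v_2$. It is a flat sphere with cone angles $\pi,2\alpha,2\beta$. In particular it is a smooth flat orbifold near $v_0$.

For small $\delta>0$ we replace the disc of radius $\delta$ about $v_1$ by a rotationally symmetric cap $C_1$ with metric $dr^2+f(r)^2d\theta^2$, $\theta\in\R/2\pi\Z$. Here $f$ is smooth and concave, $f(r)=r/a$ near $r=0$, $f'=\alpha/\pi$ near the boundary, and the boundary has length $2\alpha\delta$. We insert a cap $C_2$ at $v_2$ in the same way. The result is a smooth orbifold, which we identify with $B$, with a metric $h_0$ of curvature $K_0\geq0$. The open set
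\[
D=B-(C_1\cup C_2)
\]
is flat and is common to $B$ and $O$.

The mean value $\overline K$ of $K_0$ is positive by the Gauss--Bonnet theorem. Solve $\Delta\phi=K_0-\overline K$ and put $h_t=e^{2t\phi}h_0$. Then
\begin{equation}\label{curv}
K_t\,dA_t=\big((1-t)K_0+t\overline K\big)\,dA_0 .
\end{equation}
So $h_t$ has positive curvature for $0<t\leq1$, and $h_t\to h_0$ smoothly as $t\to0$. The following property is needed only for Theorem \ref{B}.

\begin{lemma}\label{lengths}
If first $\delta$ and then $t>0$ are small enough, there are numbers $L_0<L_1$ such that in $(B,h_t)$:
\begin{itemize}
\item[$i)$] there is a sweepout of $B$ by regions with piecewise smooth boundaries of length at most $L_0$;
\item[$ii)$] a curve joining two different cone points has length at least $L_1/2$;
\item[$iii)$] a simple closed geodesic missing the cone points has length at least $L_1$.
\end{itemize}
\end{lemma}

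\begin{proof}
Let $d_0$ be the altitude of the triangle from $v_0$ and let $d_1$ be its shorter leg, so that $d_0<d_1$. Put
\[
L_0=e^{t\max|\phi|}(2d_0+\pi\delta),\qquad L_1=2e^{-t\max|\phi|}(d_1-2\delta).
\]
Then $L_0<L_1$ when $\delta$ and $t$ are small.

$i)$ Let $x$ be the coordinate along the hypotenuse, increasing from $v_1$ to $v_2$, viewed as a function on $O$. Its level curves have length at most $2d_0$. We fill $C_1$ by concentric discs, continue with the regions $C_1\cup(D\cap\{x<s\})$, and finally fill $C_2$ by concentric annuli. The boundaries have $h_0$-length at most $2d_0+2\alpha\delta+2\beta\delta$.

$ii)$ For $j=1,2$, the open disc of radius $d_1$ about $v_j$ in $O$ is a flat cone with no other vertex. Let $C_j^+\subset B$ be the union of $C_j$ and the annulus of this cone between the radii $\delta$ and $d_1-\delta$. A curve which meets $C_j$ and leaves $C_j^+$ has length at least $L_1/2$. This proves $ii)$.

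$iii)$ Let $\gamma$ be such a geodesic and suppose that it misses both caps. Then $\gamma$ bounds a disc containing at most one of $v_0$, $C_1$, $C_2$. By \eqref{curv}, the total curvature of this disc, including the angle defects of its cone points, is at most
\[
\max\{\pi,\,2\pi-2\alpha,\,2\pi-2\beta\}+4\pi t<2\pi .
\]
This contradicts the Gauss--Bonnet theorem. So $\gamma$ meets some $C_j$. The concentric circles of $C_j^+$ have geodesic curvature bounded below by a positive constant for $h_0$, and hence also for $h_t$ with $t$ small. By the maximum principle $\gamma$ is not contained in $C_j^+$. So it crosses $C_j^+-C_j$ at least twice.
\end{proof}

\section{Twisting the Schwarz $P$ surface}

Let $P\subset\R^3$ be the Schwarz $P$ minimal surface with period lattice $\Z^3$, placed so that the origin is a node of one of its two labyrinths. We recall its classical properties.
\begin{itemize}
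\item[$a)$] $P$ is invariant under the permutations of the coordinates and under the reflections in the planes where $x$, $y$ or $z$ belongs to $\frac12\Z$. These symmetries preserve the two sides of $P$.
\item[$b)$] Each of these planes cuts $P$ orthogonally along closed convex curves.
\item[$c)$] The vertical lines over $(0,0)$ and $(\frac12,\frac12)$ are axes of the labyrinths and do not meet $P$.
\item[$d)$] $P/\Z^3$ is a closed embedded surface of genus $3$ in the cubic torus.
\end{itemize}

\begin{theorem}[Ross \cite{ross}; see also \cite{es}]\label{ross}
The surface $P/\Z^3$ has index one. Its Jacobi functions are the linear combinations of the components $N_1,N_2,N_3$ of the unit normal.
\end{theorem}

\subsection{The quarter-turn surface}\label{quarter}

Consider the rotation and the screw motion
\[
\rho(x,y,z)=(-y,x,z),\qquad \sigma(x,y,z)=(-y,x,z+1).
\]
Let $\Gamma$ be the group generated by $\sigma$ and the horizontal lattice $\Z^2$. It acts freely, and it preserves $P$ and its sides. We put
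\[
X=\R^3/\Gamma,\qquad \Sigma=P/\Gamma\subset X .
\]
Both $\Sigma$ and $P/\Z^3$ are obtained from $S=(P/\Z^2)\cap\{0\leq z\leq1\}$ by gluing its two boundary curves. So $\Sigma$ is a two-sided closed embedded minimal surface of genus $3$ in the flat manifold $X$.

The vertical translations $z\mapsto z+4s$, $s\in\R/\Z$, define an effective circle action on $X$. Its orbit space is the quotient of $\R^2$ by $\Z^2$ and $\rho$, which is the double $O$ of the isosceles right triangle with vertices
\begin{equation}\label{triangle}
v_0=(\tfrac12,0),\qquad v_1=(0,0),\qquad v_2=(\tfrac12,\tfrac12).
\end{equation}
The orbits over these points have isotropy of orders $2,4,4$, and the other orbits are free. By $c)$, the surface $\Sigma$ misses the orbits over $v_1$ and $v_2$.

\begin{proposition}\label{one}
The surface $\Sigma\subset X$ has index one and nullity one. Its Jacobi functions are the multiples of $N_3$.
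\end{proposition}

\begin{proof}
The rotation $\rho$ normalizes $\Gamma$ and so it acts on $\Sigma$. We split $H^1(\Sigma)=V_0\oplus V_1$, where $V_0$ consists of the $\rho$-invariant functions and $V_1$ of the functions with $\sum_{k=0}^3u\circ\rho^k=0$. The splitting is orthogonal for $Q$ and for the $L^2$ product.

The groups $\langle\Gamma,\rho\rangle$ and $\langle\Z^3,\rho\rangle$ coincide. So $V_0$ is also the space of $\rho$-invariant functions on $P/\Z^3$. By Theorem \ref{ross}, on $V_0$ there is exactly one negative eigenvalue, and the kernel is spanned by $N_3$.

It remains to show that $Q$ is positive definite on $V_1$. Cut $S$ into the halves $S_-=\{z\leq\frac12\}$ and $S_+=\{z\geq\frac12\}$. The Neumann eigenfunctions of either half are the restrictions of the eigenfunctions of $P/\Z^3$ which are even in $z$. By Theorem \ref{ross}, the Neumann problem has exactly one negative eigenvalue, its first eigenfunction is $\rho$-invariant, and its kernel is spanned by $N_1$ and $N_2$.

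Let $u\in V_1$. Its restriction to $S_\pm$ is orthogonal to every $\rho$-invariant function, so each half gives a nonnegative contribution to $Q(u)$. If $Q(u)=0$, then $u=\langle N,w_\pm\rangle$ on $S_\pm$ for horizontal vectors $w_\pm$. By $b)$, along each of the curves $z=0$ and $z=\frac12$ the normal takes all horizontal directions. Matching the traces at $z=\frac12$ gives $w_+=w_-=w$. The condition $u\circ\sigma=u$ at $z=0$ gives $\langle\rho N,w\rangle=\langle N,w\rangle$ on that curve. Hence $\rho w=w$, and so $w=0$.
\end{proof}

\subsection{The antipodal surface}

This subsection justifies Remark \ref{rem} and is not used later. Up to scale, the twisted surface $\Sigma^*$ of \cite{ros2} is the piece $P\cap[-\frac12,\frac12]^3$ with each boundary point $p$ identified with $-p$.

\begin{proposition}\label{four}
The index of $\Sigma^*$ is at least $4$.
\end{proposition}

\begin{proof}
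The piece $E=P\cap[0,\frac12]^3$ is a hexagon. In cyclic order, its sides lie on the planes
\[
x=0,\quad y=\tfrac12,\quad z=0,\quad x=\tfrac12,\quad y=0,\quad z=\tfrac12 .
\]
It contains a diagonal on the line $x+y=\frac12$, $z=\frac14$, and it is invariant under the half-turn $R(x,y,z)=(\frac12-y,\frac12-x,\frac12-z)$ about that line. The diagonal divides $E$ into two halves exchanged by $R$. Let $E_+$ be the one with sides on $y=0$, $z=\frac12$ and $x=0$, and let $E_-$ be the other.

The Jacobi function $N_1$ vanishes on the sides $x=0$ and $x=\frac12$. On each of the other sides it satisfies the Neumann condition and is not identically zero. So $u=|N_1|$ satisfies $Q_E(u)=0$. Consider its polarization, see \cite{bs},
\[
u^*=\min(u,u\circ R)\ \text{ on }E_+,\qquad u^*=\max(u,u\circ R)\ \text{ on }E_- .
\]
Then $Q_E(u^*)=Q_E(u)=0$, and $u^*$ vanishes on the sides $x=0$ and $y=0$.

Let $\mu$ be the first eigenvalue of $E$ with the Dirichlet condition on these two sides and the Neumann condition on the rest. If $\mu\geq0$, then $u^*$ minimizes $Q_E$ and is a Jacobi function. Near a point of the side $x=0$ where $u\circ R>0$ we have $u^*=|N_1|$. By analyticity $u^*=\pm N_1$ on all of $E$, which is impossible on the side $y=0$. Hence $\mu<0$.

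Extend the first eigenfunction to $P\cap[-\frac12,\frac12]^3$ so that it is odd in $x$, odd in $y$ and even in $z$. The extension is invariant under $p\mapsto-p$. So it defines a function on $\Sigma^*$, and $Q$ is negative on it. Permuting the coordinates we obtain three such functions. These and the constant function have four different parities under the coordinate reflections. So they are $Q$-orthogonal, and $Q$ is negative definite on their span.
\end{proof}

\section{The main results}

\subsection{Genus three}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M$ be of type $(2,a,b)$ with $a,b\leq4$. By Section \ref{seifert} this covers all the manifolds in the statement. In Section \ref{base} we can take $\alpha=\beta=\pi/4$ and the triangle \eqref{triangle}. Then the flat orbifold $D$ is an open subset of the orbit spaces of both $X$ and $M$. Let $X'\subset X$ and $M'\subset M$ be the parts lying over $D$, and denote both projections by $\Pi$. We fix $\delta$ so small that $\Sigma\subset X'$.

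\medskip

Claim 1. {\it There is an $S^1$-equivariant diffeomorphism $\Psi:X'\to M'$ covering the identity of $D$.}

\medskip

Over a disc about $v_0$, each space is the quotient of a product of a disc and $S^1$ by the involution $(q,s)\mapsto(-q,s+\frac12)$. This defines $\Psi$ there. The complement in $D$ of a smaller disc is a pair of pants, over which both spaces are trivial principal bundles. In trivializations, $\Psi$ is given by an $S^1$-valued map on a collar of one of the three boundary circles. This circle is a retract of the pair of pants, so the map extends. The claim follows.

\medskip

Now let $m>1$ be an integer with $m\equiv1\pmod 4$, and put
\[
\Phi_m(x,y,z)=(x,y,mz).
\]
This map commutes with $\Z^2$ and satisfies $\Phi_m\circ\sigma=\sigma^m\circ\Phi_m$. So it induces a covering $\Phi_m:X'\to X'$ of degree $m$ over the identity of $D$. Its deck group is $\Z_m\subset S^1$, which acts freely because $m$ is odd.

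For $0<t\leq1$, let $\eta_t$ be the $1$-form associated with $h_t$, and let $g_{t,m}$ be the metric \eqref{metric} on $M$ with $h=h_t$ and $\ell=4/m$. The form $\Psi^*\eta_t-dz/4$ is invariant and vanishes on the fibres. Hence
\[
\Psi^*\eta_t=\tfrac14\,dz+\Pi^*\omega_t
\]
for a smooth orbifold $1$-form $\omega_t$ on $D$, which does not depend on $m$. Since $\Phi_m^*dz=m\,dz$, we obtain
\begin{equation}\label{pull}
(\Psi\circ\Phi_m)^*g_{t,m}=\Pi^*h_t+\Big(dz+\frac4m\,\Pi^*\omega_t\Big)^2 .
\end{equation}

The flat metric of $X'$ is $\Pi^*h_0+dz^2$. Choose first $t$ small and then $m$ large. Then $g_{t,m}$ has positive sectional curvature on all of $M$, and the metric \eqref{pull} is as close as we wish to the flat one near $\Sigma$. Moreover $\partial_z$ is a Killing field of \eqref{pull}. By Proposition \ref{one} and Lemma \ref{ift}, there is an embedded surface $\Sigma'\subset X'$ of genus $3$, minimal for \eqref{pull}, with index one and nullity one. The map $\Psi\circ\Phi_m$ is a local isometry, so its restriction
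\[
F:\Sigma'\longrightarrow(M,g_{t,m})
\]
is a two-sided minimal immersion with the same Jacobi operator.

\medskip

Claim 2. {\it The points $p\in\Sigma'$ with $F^{-1}(F(p))=\{p\}$ form an open dense set.}

\medskip

The remaining points form the union of the closed sets $\Sigma'\cap\tau(\Sigma')$, where $\tau\in\Z_m$ is not the identity. If one of these sets had interior in $\Sigma'$, then $\tau(\Sigma')=\Sigma'$ by unique continuation. A nontrivial group of odd order would then act freely on a surface of Euler characteristic $-4$. This is impossible, and the claim is proved.

\medskip

It remains to remove the nullity. By Claim 2 there is a small ball $U\subset M$ such that $F^{-1}(U)$ is a single disc, embedded by $F$. Let $d$ be the signed distance to its image. Take a smooth function $\chi\geq0$, compactly supported in $U$ and positive somewhere on the disc, and consider the metric
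\[
g=e^{2\varepsilon\chi d^2}g_{t,m}.
\]
For small $\varepsilon>0$ it has positive sectional curvature. The exponent vanishes along $F$ together with its gradient. So the induced metric and the second fundamental form of $F$ do not change, while $Ric(N)$ decreases by $4\varepsilon\chi$. The new index form is
\[
Q_\varepsilon(u)=Q(u)+4\varepsilon\int_{\Sigma'}\chi u^2 .
\]
On the orthogonal complement of the first eigenfunction of $Q$ we have $Q\geq0$, with equality only for Jacobi functions. A nonzero Jacobi function does not vanish on an open set. So $Q_\varepsilon$ is positive definite on that complement, and $\lambda_1>0$ for $g$. Finally, $\lambda_0<0$ because $g$ has positive Ricci curvature.
\end{proof}

\subsection{Genus two}

Let $M$ be of any type $(2,a,b)$. Fix a metric $h=h_t$ as in Lemma \ref{lengths}, and consider the metrics $g_\ell$ of \eqref{metric}. Throughout this subsection $\ell_i\to0$, and $\Sigma_i\subset(M,g_{\ell_i})$ are two-sided closed embedded minimal surfaces with
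\begin{equation}\label{small}
\Area(\Sigma_i)\leq L_0\,\ell_i .
\end{equation}
The letter $C$ denotes constants independent of $i$, and we pass to subsequences when needed. The ambient curvature is bounded, so the Gauss equation and the Gauss--Bonnet theorem give
\begin{equation}\label{gb}
\int_{\Sigma_i}|A|^2=8\pi\big(genus(\Sigma_i)-1\big)+O(\ell_i).
\end{equation}

Cover $B$ by finitely many orbifold charts $U/\Z_n$, with $U$ a disc. The part of $M$ over a chart is the quotient of $U\times\R$ by a map which rotates $U$ by a generator of $\Z_n$ and translates $\R$ by $\ell/n$. The lifted metric is $h+(dz+\ell\omega)^2$ for a fixed $1$-form $\omega$ on $U$. It converges smoothly to the product metric as $\ell\to0$. We call $U\times\R$ a {\it local cover}, and we denote by $\widetilde\Sigma_i$ the preimage of $\Sigma_i$ in it.

There is $r_0>0$ such that every point of $M$ has a lift at distance at least $2r_0$ from the boundary of some local cover. For $\ell\leq r\leq r_0$, the covering map is at most $(Cr/\ell)$-to-one on the ball $B_r$ about such a lift. Hence, for every function $f\geq0$ on $\Sigma_i$,
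\begin{equation}\label{lift}
\int_{\widetilde\Sigma_i\cap B_r}f\leq\frac{Cr}{\ell_i}\int_{\Sigma_i}f .
\end{equation}
Taking $f=1$ and $r=r_0$, and then using the monotonicity formula, we get
\begin{equation}\label{growth}
\Area(\widetilde\Sigma_i\cap B_r)\leq Cr^2\qquad\text{for all }0<r\leq r_0 .
\end{equation}
These balls project onto the balls of $M$, so the same bound holds for $\Sigma_i$ in $M$.

\begin{lemma}\label{tori}
For large $i$, the surface $\Sigma_i$ is neither a sphere nor a torus.
\end{lemma}

\begin{proof}
Spheres are excluded by \eqref{gb}. Suppose that the $\Sigma_i$ are tori. By \eqref{gb} and \eqref{lift},
\[
\int_{\widetilde\Sigma_i\cap B_r}|A|^2\leq Cr\qquad\text{for }\ell_i\leq r\leq r_0 .
\]
For a small fixed $r$, the curvature estimate of Choi and Schoen \cite{cs} for minimal surfaces with small total curvature gives $|A|\leq C$ on $\Sigma_i$. Together with \eqref{growth}, this shows that in each local cover $\widetilde\Sigma_i$ converges smoothly, with finite multiplicity, to a properly embedded minimal surface, possibly empty.

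The surface $\widetilde\Sigma_i$ has vertical period $\ell_i\to0$. So the limit is $\widetilde\gamma\times\R$, where $\widetilde\gamma\subset U$ is a $\Z_n$-invariant union of disjoint embedded geodesics. In particular, $\widetilde\gamma$ can pass through the centre of $U$ only if $n\leq2$. These geodesics define a nonempty compact set in $B$. Each component $\gamma$ of this set is either a simple closed geodesic missing the cone points, or an arc joining two different cone points of order $2$.

Let $k\geq1$ be the multiplicity of $\gamma$. Away from the cone points, $\Sigma_i$ is locally the union of $k$ graphs over $\Pi^{-1}(\gamma)$. Therefore
\[
\liminf_{i\to\infty}\frac{\Area(\Sigma_i)}{\ell_i}\geq k\cdot\operatorname{length}(\gamma).
\]
If $\gamma$ is an arc, take a small circle in $B$ about one of its ends. Lift it horizontally, starting at a point not over $\gamma$, and close the lift with a piece of fibre. For large $i$ this loop meets $\Sigma_i$ transversally in exactly $k$ points. As $\Sigma_i$ separates $M$, $k$ is even.

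In both cases Lemma \ref{lengths} gives $k\cdot\operatorname{length}(\gamma)\geq L_1>L_0$, which contradicts \eqref{small}.
\end{proof}

The next lemma follows the blow-up argument of Ritor\'e and Ros \cite{rr} and Viana \cite{viana}.

\begin{lemma}\label{three}
If the $\Sigma_i$ have index one, then $genus(\Sigma_i)\leq2$ for large $i$.
\end{lemma}

\begin{proof}
Suppose that $genus(\Sigma_i)\geq3$. By \eqref{gb},
\begin{equation}\label{sixteen}
\liminf_{i\to\infty}\int_{\Sigma_i}|A|^2\geq16\pi .
\end{equation}
The areas tend to zero, so $\kappa_i=\max|A|\to\infty$. Let the maximum be attained at $p_i$, and multiply all lengths by $\kappa_i$. The local covers, centred at lifts of $p_i$, converge to $\R^3$. By \eqref{growth}, the surfaces $\widetilde\Sigma_i$ converge smoothly, with finite multiplicity, to a nonflat properly embedded minimal surface $\widetilde Y\subset\R^3$. It is connected by the strong halfspace theorem \cite{hm}.

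The numbers $\kappa_i\ell_i$ are bounded away from zero. Otherwise $\widetilde Y$ would be invariant under all vertical translations, and hence flat. So the displacements of the nontrivial deck transformations are bounded away from zero. It follows that the rescaled manifolds $(M,p_i)$ converge smoothly to a complete orientable flat manifold $\R^3/G$, and that $\Sigma_i$ converges to $\widetilde Y/G$. The limit manifold is noncompact, because the rescaled diameters tend to infinity.

Let $G_0\subset G$ be the subgroup, of index at most $2$, which preserves the sides of $\widetilde Y$. Then $Y=\widetilde Y/G_0$ is orientable and properly embedded in $\R^3/G_0$. Over a large compact domain of $Y$, the sheets of $\Sigma_i$ are graphs ordered by height. If $G_0\neq G$, the involution of $Y$ reverses this order and identifies the sheets in pairs; it fixes no sheet because $\Sigma_i$ is two-sided. In either case, the part of $\Sigma_i$ near a large compact domain of $\widetilde Y/G$ is a disjoint union of pieces, each converging smoothly to the corresponding domain of $Y$.

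The surface $Y$ is complete, two-sided and nonflat, so it is unstable \cite{fcs}. Since $\Sigma_i$ has index one, there is only one piece and $Y$ has index one. For the same reason, if $R$ is large and then $i$ is large, $\Sigma_i\cap B_R(p_i)$ is unstable and the rest of $\Sigma_i$ is stable.

Let $\zeta$ be the function equal to $0$ on $B_R(p_i)$, equal to $1$ outside $B_{R^2}(p_i)$, and affine in the logarithm of the distance to $p_i$ in between. Stability, $Ric>0$ and \eqref{growth} give
\[
\int_{\Sigma_i-B_{R^2}(p_i)}|A|^2\leq\int_{\Sigma_i}|\nabla\zeta|^2\leq\frac{C}{\log R}.
\]
As there is only one piece, we conclude that
\[
\limsup_{i\to\infty}\int_{\Sigma_i}|A|^2\leq\int_Y|A|^2+\frac{C}{\log R}.
\]
By Theorem \ref{rit}, the right side is less than $16\pi$ for large $R$. This contradicts \eqref{sixteen}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Section \ref{seifert}, the given space form is of some type $(2,a,b)$, and $g_\ell$ has positive sectional curvature for small $\ell$. The preimage of a curve of length $s$ in $B$ has area $\ell s$. So the sweepout of Lemma \ref{lengths} lifts to a sweepout of $M$ which shows that $W\leq L_0\ell$. By Theorem \ref{width}, the two-sided closed embedded minimal surfaces of least area have index one and area $W$. If for a sequence $\ell_i\to0$ one of them had genus different from $2$, we would contradict Lemma \ref{tori} or Lemma \ref{three}.
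\end{proof}

The surfaces of Theorem \ref{A} are not embedded, because $\Sigma'$ meets its small vertical translates. They show that a proof of Schoen's conjecture for embedded surfaces in the $3$-sphere would have to use embeddedness, and not only the second variation formula and the geometry of the ambient space. By Theorem \ref{B} and the earlier examples, embedded index one surfaces of genus $0$, $1$ and $2$ all occur in positively curved $3$-spheres. One case is left.

\begin{problem}
{\it Is there a metric of positive Ricci curvature on $S^3$ with an embedded minimal surface of genus $3$ and index one? Can the width of a closed $3$-manifold with positive Ricci curvature be attained by a surface of genus $3$?}
\end{problem}

\end{document}
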